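\documentclass[12pt,leqno]{amsart}

\usepackage[left=1in,right=1in,top=1in,bottom=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Ftwo}{{\mathbb F_2}}
\newcommand{\Zt}{{\mathbb Z/2\mathbb Z}}
\newcommand{\Sel}{{\mathrm{Sel}}}
\newcommand{\hatphi}{{\hat\phi}}
\newcommand{\cl}{{\mathfrak c}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\cell}{{\mathcal C}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[A Local Limit Theorem for 2-Selmer Ranks]{A Local Limit Theorem for 2-Selmer Ranks of Quadratic Twists of Elliptic Curves with Partial Rational Two-Torsion}
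\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve with exactly one rational point of order two and no cyclic 4-isogeny over its two-division field. Klagsbrun showed that, for fixed $r$, at least half of the quadratic twists of $E$ have 2-Selmer rank at least $r$. We give an asymptotic formula for the number of twists up to $X$ of 2-Selmer rank exactly $r$, uniformly for $0\le r\le c(\log\log X)^2$. As a consequence we obtain an asymptotic formula for every positive moment of the size of the 2-Selmer group. We also show that the exponent 2 in this range cannot be raised without improving the trivial bound for the 2-Selmer rank of an individual twist.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Distributions of Large Selmer Ranks}

The 2-Selmer rank of an elliptic curve $E/\Q$ is
$$d_2(E)=\dim_{\Ftwo}\Sel_2(E/\Q)-\dim_{\Ftwo}E(\Q)[2].$$
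Write $E^d$ for the quadratic twist of $E$ by $d$ and $S(X)$ for the set of squarefree integers $d$ with $|d|\le X$. We study
$$N(X,r)=|\{d\in S(X): d_2(E^d)=r\}|$$
when $r$ may grow with $X$. Throughout the paper we put
$$L=\log\log X,\qquad \alpha_r=\prod_{j\ge0}(1+2^{-j})^{-1}\prod_{j=1}^r\frac{2}{2^j-1}.$$

For many curves $N(X,r)\sim\alpha_r|S(X)|$ for each fixed $r$. This law was found by Heath-Brown \cite{HB} for the congruent number curve. It holds for curves with full rational two-torsion and no rational cyclic 4-isogeny by work of Swinnerton-Dyer \cite{SD} and Kane \cite{Kane}, and for curves without rational two-torsion by work of Smith \cite{Sm1} (see also \cite{KMR}).

Suppose now that $E(\Q)[2]\simeq\Zt$ and that $E$ has no cyclic 4-isogeny over $\Q(E[2])$. Let $\phi:E\to E'$ be the rational 2-isogeny, let
$$t(d)=\dim_{\Ftwo}\Sel_\phi(E^d/\Q)-\dim_{\Ftwo}\Sel_\hatphi(E'^d/\Q)$$
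be the 2-adic valuation of the Tamagawa ratio, and let $T(X,r)$ be the number of $d\in S(X)$ with $t(d)=r$. Klagsbrun \cite{K} proved that $t(d)$ is asymptotically Gaussian with mean $0$ and variance $L/2$. He deduced that $d_2(E^d)\ge r$ for at least half of all $d$ when $r$ is fixed. Klagsbrun and Lemke Oliver \cite{KLO} carried this over to number fields. Xiong \cite{X} found the limiting law of the $\phi$-Selmer rank on the scale $\sqrt L$, and Kane and Klagsbrun \cite{KK} found its law when $t(d)$ has a fixed value.

Smith \cite{Sm1,Sm2} then showed that the twists with $t(d)<0$ obey Heath-Brown's law, so that $N(X,r)\sim\frac12\alpha_r|S(X)|$ for fixed $r$. His error term allows $r$ to grow like a small multiple of $(\log L)^{1/4}$. His work also determines the moments of $|\Sel_2(E^d/\Q)|$ up to constant factors, a result generalized by Koymans and Smith \cite{KS}. These results do not give the asymptotic size of $N(X,r)$ for larger $r$. We prove the following.

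\begin{thm}\label{main}
Let $E/\Q$ be an elliptic curve with $E(\Q)[2]\simeq\Zt$ and with no cyclic 4-isogeny over $\Q(E[2])$. There is a constant $c>0$ such that, as $X\to\infty$,
$$N(X,r)\sim\frac{\alpha_r}{2}|S(X)|+T(X,r)\quad\text{and}\quad
\sum_{j\ge r}N(X,j)\sim\sum_{j\ge r}\Big(\frac{\alpha_j}{2}|S(X)|+T(X,j)\Big)$$
uniformly for $0\le r\le c(\log\log X)^2$. In particular, for $0\le r=o(L^{3/4})$,
$$\frac{N(X,r)}{|S(X)|}\sim\frac{\alpha_r}{2}+\frac{e^{-r^2/L}}{\sqrt{\pi L}}.$$
\end{thm}

The main term can be made explicit in the entire range. Let $\Sigma$ be the finite set of places chosen in Section \ref{bg}. A \textbf{class} is an element $\cl$ of $\prod_{v\in\Sigma}\Q_v^\times/(\Q_v^\times)^2$, and a subscript $\cl$ on $S$, $N$ or $T$ restricts $d$ to that class. Let $g$ be the additive function on squarefree integers with $g(p)=0$ for $p\in\Sigma$ and
$$g(p)=\dim_{\Ftwo} E'(\Q_p)[2]-\dim_{\Ftwo} E(\Q_p)[2]$$
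for $p\notin\Sigma$. On each class, $t(d)=t_\cl+g(d)$ for a constant $t_\cl$, and $d_2(E^d)$ has a constant parity, which we call the parity of $\cl$ (see Proposition \ref{TT}). Put $\beta(z)=(z+2+z^{-1})/4$ and
$$\lambda(z)=\frac1{\Gamma(\beta(z))}\prod_p\frac{p+z^{g(p)}}{p+1}\Big(1-\frac1p\Big)^{\beta(z)-1},\qquad
\Phi(z)=z^{t_\cl}\lambda(z)(\log X)^{\beta(z)-1},$$
where the primes are taken in increasing order.

\begin{thm}\label{explicit}
Let $E$ be as in Theorem \ref{main} and let $\cl$ be a class. Uniformly for $0\le r\le c(\log\log X)^2$ with the parity of $\cl$,
$$\frac{N_\cl(X,r)}{|S_\cl(X)|}\sim\alpha_r+\frac{\sqrt{2/\pi}}{(r^2+L^2/4)^{1/4}}\ \min_{1/2\le z\le L}z^{-r}\Phi(z).$$
\end{thm}

\begin{thm}\label{moments}
Let $E$ be as in Theorem \ref{main} and let $\cl$ be a class. For every real $k>0$,
$$\frac1{|S_\cl(X)|}\sum_{d\in S_\cl(X)}|\Sel_2(E^d/\Q)|^k\sim 2^{k(t_\cl+1)}\lambda(2^k)\,(\log X)^{(2^k+2^{-k}-2)/4}.$$
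\end{thm}

For example, the average size of $\Sel_2(E^d/\Q)$ is asymptotic to a positive multiple of $(\log X)^{1/8}$. A class fixes the sign of $d$, so these theorems also treat positive and negative twists separately.

The 2-Selmer rank can be as large as a multiple of $\log X/\log\log X$, and one would like Theorem \ref{main} for all $r$ up to that size. We do not prove this. Proposition \ref{barrier} identifies the obstacle: the range $r\le L^{\vartheta}$ for any $\vartheta>2$ would lower the constant $2$ in the trivial bound $d_2(E^d)\le(2+o(1))\log|d|/\log\log|d|$ for \emph{every} $d$. We know of no way to do that.

\subsection{Layout}
Sections \ref{bg} and \ref{twistplace} collect the facts about descent that we need. In Section \ref{large} we freeze the small prime factors of $d$ and show that the residue symbols between the large ones behave like independent coin tosses. The random matrix viewpoint is that of \cite{SD,Kane,KK}, and the separation of small and large primes follows Smith \cite{Sm2}. The description of the 2-Selmer rank as an isogeny Selmer rank plus the nullity of a random alternating form appears in \cite{Sm3} for curves with $\Q(E[2])=\Q(E'[2])$.

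The events we count have probability as small as $\exp(-cL^2\log L)$, so unusual configurations of small primes cannot simply be discarded. Section \ref{small} bounds their effect. The theorems are proved in Section \ref{pfofmain}, using a local limit theorem for $t(d)$ which is established in Appendix \ref{apf}.

Implied constants may depend on $E$, and $X$ is always taken sufficiently large. Dimensions are over $\Ftwo$, and $\omega(d)$ is the number of prime factors of $d$.

\section{Selmer Groups}\label{bg}

Choose a model $y^2=x^3+Ax^2+Bx$ for $E$ with $A,B\in\Z$, and put $D=A^2-4B$. Then $\Q(E[2])$ is the field $K=\Q(\sqrt D)$, and $\Q(E'[2])=\Q(\sqrt B)$. By \cite[Proposition 3.2]{K}, none of $B$, $D$ and $BD$ is a square. This is the only way in which we use the hypothesis on $E$.

Fix a finite set $\Sigma$ of places of $\Q$, containing $\infty$ and the primes dividing $2BD$, such that the ring of $\Sigma$-integers of $K$ is a principal ideal domain. Let $\theta,\bar\theta\in K$ be the roots of $x^2+Ax+B$. Both $\theta$ and $\theta-\bar\theta$ are $\Sigma$-units. We write $F^\times/2$ for $F^\times/(F^\times)^2$ and $K_v$ for $K\otimes\Q_v$. Hilbert symbols $(\ ,\ )_v$ and quadratic residue symbols $[\cdot/\cdot]$ take values in $\Ftwo$, while $(\cdot/\cdot)$ is the usual multiplicative residue symbol.

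The exact sequence $0\to E^d[\phi]\to E^d[2]\to E'^d[\hatphi]\to0$ induces on $H^1(\Q,\cdot)$ the exact sequence
$$\Q^\times/2\longrightarrow K^\times/2\xrightarrow{\ \mathrm N\ }\Q^\times/2$$
given by inclusion and the norm, and likewise over each $\Q_v$. The Kummer map $E^d(\Q_v)\to K_v^\times/2$ is $(x,y)\mapsto x-d\theta$, with the usual modification at points of order two. Let $W_v$ be its image, let $V_v=\mathrm NW_v$, and let $V'_v$ be the preimage of $W_v$ in $\Q_v^\times/2$. These are the local conditions defining $\Sel_2(E^d/\Q)$, $\Sel_\hatphi(E'^d/\Q)$ and $\Sel_\phi(E^d/\Q)$ respectively. We abbreviate these groups to $\Sel_2$, $\Sel_\hatphi$ and $\Sel_\phi$. The local conditions at $v$ depend only on the image of $d$ in $\Q_v^\times/2$, and they consist of the unit classes if $v\notin\Sigma$ and $v\nmid d$. Also $V'_v=V_v^\perp$ for the Hilbert symbol.

\begin{theorem}[Cassels, Greenberg, Wiles]\label{GW}
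Let $U_v\subset\Q_v^\times/2$ be subgroups, almost all equal to the group of unit classes, and let $\Sel(U)$ be the subgroup of $\Q^\times/2$ that they cut out. Then
$$\dim\Sel(U)-\dim\Sel(U^\perp)=\sum_v(\dim U_v-1).$$
\end{theorem}
\begin{proof}
This is \cite[Theorem 8.7.9]{NSW} for the module $\mu_2$.
\end{proof}

An element $b\in\Sel_\hatphi$ is everywhere locally a norm from $K$, so $b=\mathrm N\xi$ for some $\xi\in K^\times/2$. For each $v$ choose $w_v\in W_v$ of norm $b$. Then $\xi w_v$ is the image of some $\eta_v\in\Q_v^\times/2$. For $b'\in\Sel_\hatphi$ put
\begin{equation}\label{CT}
\langle b,b'\rangle=\sum_v(\eta_v,b')_v.
\end{equation}

\begin{theorem}[Cassels]\label{cassels}
The pairing \eqref{CT} is independent of the choices made, bilinear and alternating. Its kernel is the image of the last map in the exact sequence
$$0\to\langle D\rangle\to\Sel_\phi\to\Sel_2\to\Sel_\hatphi.$$
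\end{theorem}
\begin{proof}
Formula \eqref{CT} is the Cassels--Tate pairing \cite{Cas}, written as in \cite[I.6.9]{Milne} for a class that lifts globally. See \cite[Theorem 2.1]{Fisher} for the statement in this setting.
\end{proof}

The kernel of the pairing contains $B$, the image of $(0,0)$. Let its dimension be $\kappa+1$, and put
$$s=\dim\Sel_\hatphi-1,\qquad s'=\dim\Sel_\phi-1=s+t(d).$$
Theorem \ref{cassels} gives
\begin{equation}\label{d2}
d_2(E^d)=s'+\kappa=t(d)+s+\kappa,\qquad 0\le\kappa\le s,\qquad \kappa\equiv s\pmod 2.
\end{equation}
In particular $t(d)\le d_2(E^d)\le2\omega(d)+O(1)$ and $d_2(E^d)\equiv t(d)\pmod2$.

\section{Local Conditions at Twisted Places}\label{twistplace}

As in \cite{KK}, a prime $p\notin\Sigma$ has \textbf{type} 1, 2, 3 or 4 according as $\big((D/p),(B/p)\big)$ equals $(1,1)$, $(1,-1)$, $(-1,1)$ or $(-1,-1)$. The corresponding values of $g(p)$ are $0,-1,1,0$. Primes of types 1 and 2 split in $K$, and the others are inert. For each split $p\notin\Sigma$, fix a prime $\p$ of $K$ above $p$ and a generator $\pi_p$ of $\p$ in the ring of $\Sigma$-integers. We use $\p$ to embed $K$ in $\Q_p$, and we take it to be the first coordinate of $K_p=\Q_p\times\Q_p$.

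\begin{lemma}\label{localconds}
Let $p\notin\Sigma$ divide $d$. If $p$ is inert, then $W_p=\langle-d\theta\rangle$. If $p$ is split, then $W_p$ is generated by $(-d\theta,-d\bar\theta)$ and $(\theta(\theta-\bar\theta),d(\theta-\bar\theta))$, whose norms are $B$ and $d\theta$ modulo squares. Consequently $V_p$ and $V_p'$ are as follows.
$$\begin{array}{c|cccc}
\text{type}&1&2&3&4\\ \hline
V_p&\langle d\theta\rangle&\Q_p^\times/2&1&\Z_p^\times/2\\
V_p'&\langle-d\theta\rangle&1&\Q_p^\times/2&\Z_p^\times/2
\end{array}$$
\end{lemma}
\begin{proof}
The listed generators are the images of the points $(0,0)$ and $(d\theta,0)$. Their valuations show that they are independent, and $|W_p|=|E^d(\Q_p)[2]|$ because $p$ is odd. Taking norms and then orthogonal complements gives the table.
\end{proof}

\begin{proposition}\label{TT}
For $d$ in the class $\cl$ we have $t(d)=t_\cl+g(d)$, where $t_\cl=\sum_{v\in\Sigma}(\dim V_v'-1)$. The parity of $t(d)$ depends only on $\cl$, and the classes of each parity together have density $1/2$ in $S(X)$.
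\end{proposition}
\begin{proof}
The formula, which is \cite[Proposition 4.3]{K}, follows from Theorem \ref{GW} and Lemma \ref{localconds}. By Hilbert reciprocity $g(d)\equiv\sum_{v\in\Sigma}(BD,d)_v\pmod2$, which depends only on $\cl$.

Changing the component of $\cl$ at $\infty$ preserves the density of $\cl$. The group $V_\infty$ is trivial if $D<0$, is everything if $B<0$, and depends on the sign of $d$ in the remaining case, which is the case $BD>0$. On the other hand, $(BD,d)_\infty$ depends on the sign of $d$ exactly when $BD<0$. So this change always reverses the parity.
\end{proof}

\section{Residue Symbols at Large Twisted Places}\label{large}

Fix a class $\cl$ and put $Y=\exp(L^7)$. Each $d\in S_\cl(X)$ factors as
$$d=d_0\,m\,p_1\cdots p_n,\qquad Y<p_1<\dots<p_n,$$
where $d_0$ is a $\Sigma$-unit determined by $\cl$ and $m$ is a product of primes $p\le Y$ outside $\Sigma$. Let $\Sigma_m$ consist of $\Sigma$ and the primes dividing $m$, and let $\Q(\Sigma_m)$ and $K(\Sigma_m)$ be the groups of $\Sigma_m$-units modulo squares. When $p_i$ is split, we write $\p_i$ and $\pi_i$ for the chosen prime and generator.

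\begin{definition}
Given $m$, the \textbf{label} of a prime $p>Y$ records the image of $p$ in $\Q_v^\times/2$ for each $v\in\Sigma_m$. If $p$ is split, it also records the image of $\pi_p$ in $K_v^\times/2$ for each $v\in\Sigma_m$, and the symbols $[\varepsilon/\p]$ for $\varepsilon\in K(\Sigma_m)$ and for $\varepsilon=\pi_p/p$. A \textbf{cell} is a nonempty set consisting of all $d\in S_\cl(X)$ with given $m$, given $n\le L^3-\omega(m)$, and given labels of $p_1,\dots,p_n$.
\end{definition}

By reciprocity in $\Q$ and in $K$, the quantities
$$[p_i/p_j]+[p_j/p_i],\qquad[\pi_i/\p_j]+[\pi_j/\p_i],\qquad [b/p_j]\quad(b\in\Q(\Sigma_m))$$
are constant on a cell. So are the types of the $p_i$ and the number $t=t(d)$. For $i<j$ put $a_{ij}=a_{ji}=[p_i/p_j]$, and put $\gamma_{ij}=[\pi_i/\p_j]$ if $p_i$ and $p_j$ are both split. The pair $(a,\gamma)$ is a vector in $\Ftwo^\nu$ for some $\nu\le L^6$. We call a cell $\cell$ \textbf{regular} if every vector in $\Ftwo^\nu$ arises from between $(1-e^{-L^3})2^{-\nu}|\cell|$ and $(1+e^{-L^3})2^{-\nu}|\cell|$ elements of $\cell$.

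To see that nearly all twists lie in regular cells, we use a bilinear estimate of a standard kind; compare \cite{HB,FIMR,Sm1}.

\begin{lemma}\label{bilinear}
Let $\chi_p(q)$ denote $(p/q)$, or else, with $p$ and $q$ restricted to split primes, one of $(\pi_p/\mathfrak q)$ and $(p\pi_p/\mathfrak q)$, where $\mathfrak q$ is the chosen prime above $q$. If $x\le X$ and $f_1,f_2$ take values in $[-1,1]$, then
$$\sum_{Y<p<q,\ pq\le x}f_1(p)f_2(q)\chi_p(q)\ll xY^{-1/60}(\log X)^2.$$
\end{lemma}
\begin{proof}
In each case $\chi_p$ extends to a real ray class character of $\Q$ or of $K$. For $p\ne p'$ the character $\chi_p\chi_{p'}$ is ramified above $p$, so it is nonprincipal, and its modulus has norm $O(pp')$. A weak form of Landau's P\'olya--Vinogradov inequality \cite{Landau} therefore gives $\sum_{\mathrm N\mathfrak a\le y}\chi_p\chi_{p'}(\mathfrak a)\ll pp'y^{1/2}$.

Let $\mathcal S$ be the sum of $f_1(p)f_2(q)\chi_p(q)$ over a box contained in $(P,2P]\times(Q,2Q]$, where $Y\le P\le Q$. Apply H\"older's inequality in $p$, expand the tenth power of the sum over $q$ as a sum over ideals with bounded coefficients, and apply Cauchy's inequality. This gives
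$$\mathcal S^{10}\ll P^9Q^5\bigg(\sum_{\mathrm N\mathfrak a\le(2Q)^{10}}\Big(\sum_{P<p\le2P}\chi_p(\mathfrak a)\Big)^2\bigg)^{1/2}\ll P^9Q^5(PQ^{10}+P^4Q^5)^{1/2}.$$
Hence $\mathcal S\ll PQY^{-1/20}$.

Now cut $(Y,X]$ into $O(\delta^{-1}\log X)$ intervals $(P,(1+\delta)P]$, where $\delta=Y^{-1/60}$. The boxes contained in the region of summation contribute $O(xY^{-1/20}\delta^{-2}(\log X)^2)$. Every other pair in the sum has $q\le(1+\delta)p$ or $pq\ge x(1+\delta)^{-2}$, and there are $O(\delta x)$ such pairs.
\end{proof}

\begin{proposition}\label{regular}
All but $O(Xe^{-L^3})$ elements of $S_\cl(X)$ lie in regular cells.
\end{proposition}
\begin{proof}
We have
\begin{equation}\label{omega}
|\{d\in S(X):\omega(d)\ge k\}|\le \frac{2X}{k!}\Big(\sum_{p\le X}\frac1p\Big)^k,
\end{equation}
so only $O(Xe^{-L^3})$ elements lie in no cell.

If $\cell$ is not regular, then by Fourier inversion some nontrivial character $\psi$ of $\Ftwo^\nu$ satisfies $|\sum_{d\in\cell}\psi(a,\gamma)|\ge e^{-L^3}2^{-\nu}|\cell|$. Choose $i<j$ such that $\psi$ involves $a_{ij}$ or $\gamma_{ij}$. Once the primes other than $p_i$ and $p_j$ are fixed, the sum over $p_i$ and $p_j$ has the form in Lemma \ref{bilinear}, since a label is a condition on a single prime. Summing over the other primes gives
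$$\sum_{d\in\cell}\psi(a,\gamma)\ll \frac Xm\,Y^{-1/60}(\log X)^3.$$
Thus $|\cell|\le(X/m)\exp(-L^7/60+O(L^6))$. There are $\exp(O(L^3))$ labels, and so $\exp(O(L^6))$ cells, for each $m$. Summing over the cells and over $m$ completes the proof.
\end{proof}

Define $Z=\Sel_\hatphi\cap\Q(\Sigma_m)$ and $Z'=\Sel_\phi\cap\Q(\Sigma_m)$. By Lemma \ref{localconds}, these groups are constant on a cell. They contain $B$ and $D$ respectively. Put
$$s_0=\dim Z-1,\qquad s_0'=\dim Z'-1,\qquad\tau=t+s_0-s_0'.$$

For the rest of this section, fix a regular cell and let $\Prob$ be the uniform probability measure on it. We write elements of $\Sel_\phi$ and $\Sel_\hatphi$ as $b=b_0\prod p_i^{y_i}$ with $b_0\in\Q(\Sigma_m)$ and $y_i\in\{0,1\}$. In this way both groups lie in the fixed space $\Q(\Sigma_m)\times\Ftwo^n$ as $d$ varies in the cell.

\begin{proposition}\label{isog}
The subspaces $\Sel_\hatphi$ and $\Sel_\phi$ depend only on $a$. For $k\ge1$,
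$$\Prob(s\ge s_0+k+1)\ll2^{-k\tau-k(k-1)/2},\qquad \Prob(s'\ge s_0'+k+1)\ll2^{k\tau-k(k-1)/2}.$$
The term $+1$ may be omitted from the first bound if some $p_i$ has type 3 or 4, and from the second if some $p_i$ has type 2 or 4.
\end{proposition}
\begin{proof}
We treat $\Sel_\hatphi$. The proof for $\Sel_\phi$ is the same, with types 2 and 3 exchanged and $\theta$ replaced by $-\theta$. We may assume $n\ge1$.

Let $J$ be the set of $j$ such that $p_j$ has type 1 or 3. Let $\mathcal R$ be the Selmer group obtained by enlarging $V_{p_j}$ to $\Q_{p_j}^\times/2$ for type 1 and to $\Z_{p_j}^\times/2$ for type 3. This subspace is constant on the cell. Its dual Selmer group is $Z'$, so Theorem \ref{GW} gives $\dim\mathcal R=\dim Z'-t+|J|$. That is, $\dim\mathcal R/Z=|J|-\tau$.

An element $b\in\mathcal R$ lies in $\Sel_\hatphi$ exactly when $b(d\theta)^{y_j}$ is a square in $\Q_{p_j}$ for every $j\in J$ (for type 3 we have $y_j=0$). These conditions take the form
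\begin{equation}\label{laplace}
\sum_{i\ne j}(y_i+y_j)a_{ij}=\ell_j(b)\qquad(j\in J),
\end{equation}
where $\ell_j$ depends only on the cell. This proves the first assertion.

Fix an index $i_0$, with $p_{i_0}$ of type 3 or 4 if possible. In that case $y_{i_0}$ vanishes on $\mathcal R$. The event to be bounded implies that $\Sel_\hatphi/Z$ contains a $k$-dimensional subspace of $\mathcal R/Z$ on which $y_{i_0}$ vanishes and $(y_1,\dots,y_n)$ is injective. There are at most $4\cdot2^{k(|J|-\tau-k)}$ such subspaces.

Fix one, lift a basis of it to $\mathcal R$, and let $\mathbf y_i\in\Ftwo^k$ list the coordinates $y_i$ of the $k$ lifts. The $\mathbf y_i$ span $\Ftwo^k$, and $\mathbf y_{i_0}=0$. Condition \eqref{laplace} for the $k$ lifts is a system of $k|J|$ equations in $a$. A linear relation among their left sides is a family of vectors $\mathbf x_i\in\Ftwo^k$, zero for $i\notin J$, such that
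$$(\mathbf x_i+\mathbf x_j)\cdot(\mathbf y_i+\mathbf y_j)=0\quad\text{for all }i,j.$$
The vectors $\mathbf x'_i=\mathbf x_i+\mathbf x_{i_0}$ then satisfy $\mathbf x_i'\cdot\mathbf y_i=0$ and $\mathbf x_i'\cdot\mathbf y_j=\mathbf x_j'\cdot\mathbf y_i$. Choose $k$ indices for which the $\mathbf y_i$ form a basis. The alternating $k\times k$ matrix $(\mathbf x'_i\cdot\mathbf y_j)$ on these indices determines $\mathbf x'_i$ for these indices, and hence for all indices. Allowing for the choice of $\mathbf x_{i_0}$, there are at most $2^{k(k+1)/2}$ relations. So the system holds with probability $O(2^{-k|J|+k(k+1)/2})$. Multiplying by the number of subspaces gives the result.
\end{proof}

\begin{proposition}\label{pairing}
For $k\ge0$ we have $\Prob(\kappa\ge s_0+k)\ll2^{-k(k-1)/2}$. If $s_0=0$, then for each value of $a$ and each $r\ge0$ with $r\equiv s\pmod2$,
$$\Prob(\kappa=r\mid a)=2\alpha_r+O(2^{-s}+e^{-L^3}).$$
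\end{proposition}
\begin{proof}
Fix $a$, and call a quantity \emph{fixed} if it is the same for all $d$ in the cell with this value of $a$. Let $b,b'\in\Sel_\hatphi$ have coordinates $y_i,y_i'$. These vanish when $p_i$ is inert. We claim that
\begin{equation}\label{vary}
\langle b,b'\rangle=\sum_{i<j}\gamma_{ij}(y_iy_j'+y_jy_i')+(\text{a fixed term}).
\end{equation}

Represent $b$ by a squarefree integer and write $b=\mathrm N\xi$. In the ring of $\Sigma$-integers, $(\xi)=\mathfrak a\bar{\mathfrak a}^{-1}\prod_{p\mid b,\,p\notin\Sigma}\p$ for some ideal $\mathfrak a$. Since $\mathfrak a$ is principal, we may take $\xi=\xi_0\prod\pi_i^{y_i}$ with $\xi_0\in K(\Sigma_m)$. The label of $p_i$ determines the rational $\Sigma$-unit $\mathrm N\pi_i/p_i$ modulo squares, so the same $\xi_0$ serves for all the $d$ under consideration. We now examine the terms of \eqref{CT}.

If $v\in\Sigma_m$, the images of $d$, $\xi$ and $b'$ at $v$ are fixed, so we may make fixed choices and the term is fixed. If $v\notin\Sigma$ and $v\nmid d$, then $\xi\in W_v$ and we take $\eta_v=1$.

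Let $v=p_j$ be inert. A unit of $K_v$ is a square exactly when its norm is. If $[b/p_j]=0$, then $\xi$ is a square and we take $\eta_v=1$. Otherwise $p_j$ has type 4 and $\xi\theta$ is a square, and we take $w_v=-d\theta$ and $\eta_v=-d$. In both cases the term is $[b/p_j][b'/p_j]$, which is fixed.

Let $v=p_j$ be split. Then $b=B^\epsilon(d\theta)^{y_j}$ in $\Q_v^\times/2$ for a fixed $\epsilon\in\{0,1\}$. By Lemma \ref{localconds} we may take
$$\eta_v=\xi\,(-d\theta)^\epsilon\big(\theta(\theta-\bar\theta)\big)^{y_j}\in K_{\p_j}=\Q_v.$$
This element has valuation $y_j+\epsilon$, and the residue symbol of $\eta_v/p_j^{y_j+\epsilon}$ is $\sum_{i\ne j}y_i[\pi_i/\p_j]$ plus a fixed term. The image of $b'$ at $v$ is fixed and has valuation $y_j'$. So $(\eta_v,b')_v$ is $y_j'\sum_{i\ne j}y_i[\pi_i/\p_j]$ plus a fixed term. Summing over $j$ and using reciprocity proves \eqref{vary}.

Let $U$ be a complement to $Z$ in $\Sel_\hatphi$, of dimension $N=s-s_0$. The coordinates $y_i$ at the split primes embed $U$, so the sum in \eqref{vary} defines a surjective linear map from the space of vectors $\gamma$ to the alternating forms on $U$. Up to a factor $1+O(e^{-L^3})$ in each probability, the restriction of the pairing to $U$ is therefore a uniformly random alternating form. Its nullity is at least $\kappa-s_0$, and it equals $\kappa$ if $s_0=0$.

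A given $k$-dimensional subspace of $U$ lies in the kernel of a uniform alternating form with probability $2^{-k(N-k)-k(k-1)/2}$, and there are at most $4\cdot2^{k(N-k)}$ such subspaces. This gives the first bound. For $r\le N$ with $r\equiv N\pmod2$, the standard count of alternating matrices shows that the nullity is $r$ with probability
$$2^{-r(r-1)/2}\prod_{i=1}^r\frac{1-2^{r-N-i}}{1-2^{-i}}\prod_{i=1}^{(N-r)/2}(1-2^{1-2i})=2\alpha_r\big(1+O(2^{r-N})\big).$$
The estimate on the right holds trivially for $r>N$, and $2^r\alpha_r$ is bounded. The second assertion follows.
\end{proof}

\section{Residue Symbols at Small Twisted Places}\label{small}

It remains to control $s_0$ and $s_0'$. In this section and the next, $m$ runs over squarefree products of at most $L^3$ primes $p\le Y$ outside $\Sigma$. Thus $m\le\exp(L^{10})$, and for $z\ge1$,
\begin{equation}\label{mertens}
\sum_m\frac{z^{\omega(m)}}m\le\exp(O(z\log L)).
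\end{equation}

Put $Y_1=\exp(\sqrt{\log X})$. The theorems of Page and Siegel--Walfisz \cite[Chapters 14, 20, 22]{Dav} give
\begin{equation}\label{page}
\sum_{Y_1<p\le X}\frac{(b/p)}p=O(1)
\end{equation}
for all squarefree $b\ne1$ with $|b|\le\exp(L^{11})$, with at most one exception $b_1$, which satisfies $|b_1|>\log X$. If $b_1$ exists, we call the four elements of $b_1\langle B,D\rangle$ \textbf{exceptional} and let $q_1$ be the product of the primes outside $\Sigma$ dividing $b_1$. Then $q_1\gg\log X$, and $q_1\mid m$ whenever $\Q(\Sigma_m)$ contains an exceptional element.

\begin{lemma}\label{sieve}
Fix $m$ and $\rho\ge1$. The sum of $\rho^{g(p_1\cdots p_n)}$ over the $d\in S_\cl(X)$ with this value of $m$ is at most
$$\frac Xm\exp\big((\beta(\rho)-1)L+O(\rho)\big).$$
This bound may be multiplied by $e^{-\rho L/16}$ if the sum is restricted in any one of the following ways:
\begin{enumerate}[(i)]
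\item $Z$ contains a given nonexceptional $b\notin\langle B\rangle$;
\item $\rho=1$, and $Z'$ contains a given nonexceptional $b\notin\langle D\rangle$;
\item $\rho=1$, and no $p_i$ has type 4.
\end{enumerate}
\end{lemma}
\begin{proof}
If $f$ is multiplicative and supported on squarefree numbers, with $0\le f(p)\le\rho$, then
$$\sum_{k\le x}f(k)\ll\frac{\rho x}{\log x}\exp\Big(\sum_{p\le x}\frac{f(p)}p\Big)$$
by \cite[Theorem III.3.5]{Ten}. We use this with $x=X/m$. Each type has density $1/4$, so $\sum_{p\le X}\rho^{g(p)}/p=\beta(\rho)L+O(\rho)$, and the first bound follows.

In case (i), no $p_i$ is a prime of type 3 with $(b/p_i)=-1$. The indicator function of such primes is $\frac18(1-(D/p))(1+(B/p))(1-(b/p))$. By \eqref{page}, the sum of their reciprocals over $(Y_1,X]$ is at least $L/16-O(1)$, and we may set $f(p)=0$ in place of $\rho$ at these primes. Case (ii) is the same with primes of type 2, and in case (iii) we remove all primes of type 4 in $(Y_1,X]$.
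\end{proof}

Call a cell \textbf{generic} if it is regular, $s_0=s_0'=0$, and some $p_i$ has type 4.

\begin{proposition}\label{generic}
All but $O(Xe^{-L/17})$ elements of $S_\cl(X)$ lie in generic cells.
\end{proposition}
\begin{proof}
There are $O(X/\log X)$ multiples of $q_1$ in $S(X)$. For the other twists, use Proposition \ref{regular} and Lemma \ref{sieve} with $\rho=1$. Sum over the $O(2^{\omega(m)})$ elements $b\in\Q(\Sigma_m)$, and then over $m$ by \eqref{mertens}.
\end{proof}

This estimate is too weak when $r$ is large compared with $L$, and we then need an exponential moment of $s_0$ and $s_0'$. Consider the matrices $([p/q])_{p\in P,\,q\in Q}$, where $P$ and $Q$ are disjoint sets of primes dividing $m$. Let $h(m)$ be $\omega(m)$ minus the largest rank of such a matrix. Let $m_i$ be the product of the primes of type $i$ dividing $m$.

\begin{lemma}\label{hbound}
We have $s_0\le h(m_1)+\omega(m_2)+|\Sigma|$ and $s_0'\le h(m_1)+\omega(m_3)+|\Sigma|$.
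\end{lemma}
\begin{proof}
Elements of $Z$ have even valuation at inert primes outside $\Sigma$. So the positive divisors of $m_1$ lying in $Z$ form a subspace of codimension at most $\omega(m_2)+|\Sigma|$. The local conditions at the primes $q\mid m_1$ place this subspace in the kernel of a square matrix of size $\omega(m_1)$ whose off-diagonal entries are the $[p/q]$. The nullity of such a matrix is at most $h(m_1)$. The argument for $Z'$ is the same.
\end{proof}

Put $Y_0=L^{300}$ and $H=\sum_{Y_0<p\le Y}1/p\asymp\log L$. A \emph{random prime} will mean one taking each value $p\in(Y_0,Y]$ with probability $1/(Hp)$.

\begin{lemma}\label{rank}
Let $\sqrt L/5\le\ell\le L^3/4$, and let $P_1,\dots,P_{2\ell},Q_1,\dots,Q_{2\ell}$ be independent random primes. The probability that they are distinct and that the matrix $([P_i/Q_j])$ has rank at most $\ell$ is $O((8/L)^\ell)$.
\end{lemma}
\begin{proof}
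Call a squarefree $b>1$ \emph{biased} if $|\sum_{Y_0<q\le Y}(b/q)/q|>1/L$, where $q$ runs over primes. We first show that there are $O(x^{1/2})$ biased $b\le x$ when $Y_0\le x\le\exp(L^{10})$. We use the classical device of applying the large sieve to a high power of a sum over primes.

Cut $(Y_0,Y]$ into at most $2L^7$ intervals, each contained in some $(Q,2Q]$ with $Q\ge Y_0$. If $b$ is biased, then the sum over one of these intervals $I$ exceeds $L^{-9}$ in absolute value. Let $k=\lceil2\log x/\log Y_0\rceil$, so that $Q^k\ge x^2$ and $k\le3\log x/\log Y_0\le L^{10}/2$. Distinct $b\le x$ give distinct primitive characters of conductor at most $4x$, so the large sieve \cite[Chapter 27]{Dav} gives
$$\sum_{b\le x}\Big|\sum_{q\in I}\frac{(b/q)}q\Big|^{2k}\ll\big(x^2+(2Q)^k\big)\,k!\,Q^{-k}\ll(2k)^k.$$
The number of biased $b\le x$ is therefore $\ll L^7(2kL^{18})^k\le L^{35k}\le x^{1/2}$.

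By partial summation, a product of $w$ independent random primes, with $\ell/10\le w\le2\ell$, is squarefree and biased with probability $\ll w!\,Y_0^{-w/2}\le L^{-147w}\le L^{-\ell}$. At a cost of $O((4/L)^\ell)$, we may thus assume that no product of at least $\ell/10$ of the $P_i$ is biased.

If the rank is at most $\ell$, then some $\ell$ columns span the column space. Choose these columns, in at most $4^\ell$ ways, and condition on the corresponding $Q_j$ and on all the $P_i$. The vectors in $\Ftwo^{2\ell}$ orthogonal to the chosen columns form a space of dimension at least $\ell$. At most $2^{2\ell/3}$ vectors in $\Ftwo^{2\ell}$ have weight less than $\ell/10$, and $L2^{2\ell/3}<2^\ell$. By adjoining one basis vector at a time, we find in this space a subspace $U$ with $|U|\ge L$ whose nonzero vectors all have weight at least $\ell/10$.

Identify vectors with products of the $P_i$. Each of the remaining $\ell$ primes $Q_j$ must satisfy $(b/Q_j)=1$ for all $b\in U$. The function $q\mapsto|U|^{-1}\sum_{b\in U}(b/q)$ is nonnegative and equals $1$ at such primes. Its mean is at most $2/L$, since no $b\in U$ is biased. So the conditional probability is at most $(2/L)^\ell$, and the lemma follows.
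\end{proof}

\begin{proposition}\label{expmoment}
For $1\le\rho\le L$, put $w(m)=\rho^{2h(m_1)+\omega(m_2)+\omega(m_3)}$. Then
$$\sum_m\frac{2^{\omega(m)}w(m)}m\le\exp\Big(O\big(\rho^2+\rho\sqrt L\log L\big)\Big).$$
\end{proposition}
\begin{proof}
By \eqref{mertens} it suffices to bound $\sum_m2^{\omega(m)}\rho^{2h(m)}/m$. Since $h(m'm'')\le\omega(m')+h(m'')$, we may treat the primes up to $Y_0$ and those above $Y_0$ separately. With $N=\max(\rho^2,\sqrt L)$, the former contribute a factor of at most
$$\prod_{p\le Y_0}\Big(1+\frac{2N}p\Big)\le\prod_{k\le N}\frac{3N}k\cdot\exp\Big(2N\sum_{\sqrt L<p\le Y_0}\frac1p\Big)=e^{O(N)}.$$

Now consider products $m$ of $k$ primes from $(Y_0,Y]$. Those with $k\le\sqrt L$ contribute at most $(2\rho^2)^{\sqrt L}e^H$ in total. For $\sqrt L<k\le L^3$, apply Lemma \ref{rank} with $\ell=\lfloor k/4\rfloor$. It shows that $k$ independent random primes have a squarefree product $m$ with $h(m)>3k/4$ with probability $O((8/L)^\ell)=O(H^{-k})$. So these values of $k$ contribute
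$$\ll\sum_k\frac{(2H)^k}{k!}\big(\rho^{3k/2}+\rho^{2k}H^{-k}\big)\le\exp(2\rho^{3/2}H)+\exp(2\rho^2).$$
Since $\rho^{3/2}H\ll\rho\sqrt L\log L$, this proves the proposition.
\end{proof}

\section{Proof of Main Theorems}\label{pfofmain}

We need the following description of the distribution of $t(d)$. For real $\rho\ge1/2$ put
$$\mu=\mu(\rho)=\rho\,\Phi'(\rho)/\Phi(\rho),\qquad\sigma^2=\tfrac14L(\rho+\rho^{-1}).$$

\begin{theorem}\label{LLT}
For $\rho\ge1/2$ we have
\begin{equation}\label{mu}
\log\lambda(\rho)\ll\rho\log4\rho,\qquad\mu=\tfrac14L(\rho-\rho^{-1})+O(\rho\log4\rho).
\end{equation}
There is $c_0>0$ such that the following hold uniformly for $1/2\le\rho\le c_0L$.
\begin{enumerate}[(i)]
\item Uniformly for integers $u$ with the parity of $\cl$,
$$\frac{T_\cl(X,u)}{|S_\cl(X)|}=\sqrt{\frac2\pi}\,\frac{\rho^{-u}\Phi(\rho)}\sigma\Big(e^{-(u-\mu)^2/2\sigma^2}+o(1)\Big).$$
\item We have $\sum_{d\in S_\cl(X)}\rho^{t(d)}\sim\Phi(\rho)|S_\cl(X)|$. If $q\le X^{1/3}$ is squarefree with no prime factor in $\Sigma$, then the multiples of $q$ contribute $O(\rho^{g(q)}\Phi(\rho)X/q)$ to this sum.
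\end{enumerate}
\end{theorem}
\begin{proof}
The proof is given in Appendix \ref{apf}.
\end{proof}

Take $\rho=1$ in (i) and sum over $|u|\le C\sigma$, with $C$ arbitrarily large. This shows that
\begin{equation}\label{half}
|\{d\in S_\cl(X):t(d)<0\}|\sim\tfrac12|S_\cl(X)|.
\end{equation}
The same choice of $\rho$ gives $T_\cl(X,u)\ll X/\sqrt L$ for every $u$.

From now on $c$ is a sufficiently small constant, and $r$ is an integer with the parity of $\cl$ and $0\le r\le cL^2$. Let $\rho$ minimize $z^{-r}\Phi(z)$ on $[1/2,L]$. By \eqref{mu} we have $\mu(1/2)<r<\mu(L)$, so $\rho$ is an interior point and $\mu(\rho)=r$. It follows from \eqref{mu} that $\rho\le5cL\le c_0L$ and $\sigma^4\sim r^2+L^2/4$. Theorem \ref{LLT} now gives
\begin{equation}\label{Tr}
\frac{T_\cl(X,r)}{|S_\cl(X)|}\sim\frac{\sqrt{2/\pi}}{(r^2+L^2/4)^{1/4}}\,\rho^{-r}\Phi(\rho),\qquad T_\cl(X,u)\ll\rho^{r-u}\,T_\cl(X,r)\quad(u\in\Z).
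\end{equation}
We compare $N_\cl$ with $T_\cl$ separately for $r\le L/10$ and $r\ge L/10$.

\begin{proposition}\label{lowrange}
If $r\le L/10$, then
$$N_\cl(X,r)=2\alpha_r\,|\{d\in S_\cl(X):t(d)<0\}|+T_\cl(X,r)\Big(1+O\big(2^{-r/4}+(\log X)^{-1/200}\big)\Big).$$
\end{proposition}
\begin{proof}
Here $\rho\le1.3$ by \eqref{mu}. Since $\beta(\rho)-1\ge(\log\rho)^2/4$, we have $\rho^{-r}\Phi(\rho)\gg e^{-r^2/L}$, and so $T_\cl(X,r)\gg XL^{-1/2}e^{-L/100}$. By Proposition \ref{generic}, we may therefore restrict all three counts to generic cells.

Consider a generic cell with $t=u$, so that $\tau=u$ and $u\equiv r\pmod2$. Let $P$ be the proportion of its elements with $d_2(E^d)=r$. We estimate $P$ using \eqref{d2} and Propositions \ref{isog} and \ref{pairing}.

If $u>r$, then $P=0$. If $u=r$, then $P=\Prob(s=0)=1+O(2^{-r})$.

If $0\le u=r-2k$ with $k\ge1$, then
$$P\le\Prob(s\ge k)\ll2^{-ku-k(k-1)/2}\le2^{-k(r-2)/4}.$$
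By \eqref{Tr}, these cells contribute
$$\ll T_\cl(X,r)\sum_{1\le k\le r/2}1.3^{2k}\,2^{-k(r-2)/4}\ll2^{-r/4}\,T_\cl(X,r).$$

Finally let $u<0$. With probability $1+O(2^u)$ we have $s'=0$, in which case $s=-u$ and $d_2(E^d)=\kappa$. Hence $P=2\alpha_r+O(2^u+e^{-L^3})$. We also have
$$P\le\Prob(s'\ge r/2)+\Prob(\kappa\ge r/2)\ll2^{-r^2/10}$$
and $\alpha_r\ll2^{-r^2/10}$. Together these give $P=2\alpha_r+O(2^{u/2-r^2/20}+e^{-L^3})$. Since $1.3<\sqrt2$, the total error from these cells is
$$\ll Xe^{-L^3}+T_\cl(X,r)\sum_{u<0}1.3^{r-u}\,2^{u/2-r^2/20}\ll2^{-r/4}\,T_\cl(X,r).$$
This proves the proposition.
\end{proof}

\begin{proposition}\label{highrange}
If $L/10\le r\le cL^2$, then the number of $d\in S_\cl(X)$ with $d_2(E^d)\ge r$ and $d_2(E^d)\ne t(d)$ is $O\big(T_\cl(X,r)(\log X)^{-1/200}\big)$.
\end{proposition}
\begin{proof}
By \eqref{mu} we have $\rho\ge1.2$ and $r\asymp\rho L$. In particular $\beta(\rho)-1=\rho(1-\rho^{-1})^2/4\ge\rho/144$. Put
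$$\Psi=X\rho^{-r}e^{(\beta(\rho)-1)L}.$$
Then $\Psi\ge XL^{-r}$, and $T_\cl(X,r)=\Psi e^{o(r)}$ by \eqref{mu} and \eqref{Tr}. Since $\rho\le5cL$, we may choose $c$ so small that the sum in Proposition \ref{expmoment} is at most $e^{\rho L/1000}$.

Let $k=\lceil r^{2/3}\rceil$. In a regular cell, apply the first bound of Proposition \ref{isog} if $\tau\ge0$ and the second if $\tau<0$, and apply Proposition \ref{pairing}. Outside an event of probability $O(2^{-k(k-1)/2})$, we find that $s'\le\max(s_0',t+s_0)+k$ and $\kappa\le s_0+k$. So
$$d_2(E^d)\le\max(s_0+s_0',\,t+2s_0)+2k$$
and $d$ lies in a regular cell, for all but $O(X2^{-k(k-1)/2}+Xe^{-L^3})=O(\Psi e^{-r})$ twists. It remains to consider the regular cells on which this maximum is at least $r'=r-2k$. Note that $\rho^{r-r'}=e^{o(r)}$, and that Lemma \ref{hbound} gives
\begin{equation}\label{weights}
\rho^{s_0+s_0'}\le\rho^{O(1)}w(m),\qquad\rho^{t+2s_0}\le\rho^{O(1)}w(m)\,\rho^{g(p_1\cdots p_n)}.
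\end{equation}

\emph{Case 1: $s_0+s_0'\ge r'$.} By \eqref{weights}, the number of twists in these cells is at most
$$\rho^{-r'+O(1)}\sum_m\frac Xm\,w(m)\le\Psi\exp\Big(\frac{\rho L}{1000}-\frac{\rho L}{144}+o(r)\Big).$$

\emph{Case 2: $t+2s_0\ge r'$, and $Z$ contains a nonexceptional $b\notin\langle B\rangle$.} There are $O(2^{\omega(m)})$ choices of $b$ for each $m$. By \eqref{weights} and Lemma \ref{sieve}(i), the number of twists is at most
$$\Psi e^{-\rho L/16+o(r)}\sum_m\frac{2^{\omega(m)}w(m)}m\le\Psi\exp\Big(\frac{\rho L}{1000}-\frac{\rho L}{16}+o(r)\Big).$$

In the remaining cells, every element of $Z$ outside $\langle B\rangle$ is exceptional. Thus $|Z|\le6$, so $s_0\le1$ and $t\ge r'-2$. If $s_0=1$, then $q_1\mid m$ and every prime factor of $q_1$ is split, so $g(q_1)\le0$.

\emph{Case 3: the remaining cells with $\omega(m)\ge r/4$.} By Lemma \ref{sieve} and \eqref{mertens}, the number of twists is at most
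$$\rho^{2-r'}2^{-r/4}\sum_d2^{\omega(m)}\rho^{t(d)}\le\Psi\,2^{-r/4}e^{o(r)},$$
where $d$ runs over these cells.

\emph{Case 4: the remaining cells with $\omega(m)<r/4$.} Here $s_0'\le r/4+O(1)$, so $\tau\ge r/2$. Also $g(p_1\cdots p_n)=t-t_\cl-g(m)>0$, so some $p_i$ has type 3. Proposition \ref{isog} gives $\Prob(s\ge s_0+j)\ll2^{-jr/2}$ for $j\ge1$. The mean of $\rho^{2s}\mathbf 1_{s\ge1}$ over the cell is therefore $O(\rho^22^{-r/2})$ if $s_0=0$ and $O(\rho^2)$ if $s_0=1$. By \eqref{d2}, the twists we are counting have $s\ge1$ and $t+2s\ge r$. By Theorem \ref{LLT}(ii) and \eqref{Tr}, their number is
$$\ll\rho^{2-r}\bigg(2^{-r/2}\sum_{d\in S_\cl(X)}\rho^{t(d)}+\sum_{d\in S_\cl(X),\ q_1\mid d}\rho^{t(d)}\bigg)\ll L^3\,T_\cl(X,r)\Big(2^{-r/2}+\frac1{\log X}\Big),$$
where the second sum is present only if some cell in this case has $s_0=1$.

Each of the four bounds is $O(T_\cl(X,r)e^{-L/200})$, as required.
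\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
We claim that
\begin{equation}\label{classwise}
N_\cl(X,r)\sim\alpha_r|S_\cl(X)|+T_\cl(X,r)
\end{equation}
uniformly in $r$. For $r\ge L/10$ this follows from Proposition \ref{highrange}, because $d_2(E^d)\ge t(d)$ and $\alpha_rX\ll2^{-r(r-1)/2}X=o(T_\cl(X,r))$. For $r\le L/10$ we use Proposition \ref{lowrange} and \eqref{half}. The error $2^{-r/4}T_\cl(X,r)$ is $o(T_\cl(X,r))$ when $r\ge(\log L)^{1/3}$, and it is $O(X/\sqrt L)=o(\alpha_rX)$ otherwise. This proves \eqref{classwise}, and the theorem follows from \eqref{Tr}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Sum \eqref{classwise} over the classes with the parity of $r$ and use Proposition \ref{TT}. This gives the first formula.

For $L/10\le r\le cL^2$ with the parity of $\cl$, Proposition \ref{highrange} shows that $\sum_{j\ge r}N_\cl(X,j)\sim\sum_{j\ge r}T_\cl(X,j)$, and $X\sum_{j\ge r}\alpha_j$ is negligible in comparison. For the other parity we replace $r$ by $r+1$, after decreasing $c$. This gives the second formula for $r\ge L/10$. Adding the first formula for $r\le j<L/10$ gives it in general.

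If $r=o(L^{3/4})$, apply Theorem \ref{LLT}(i) with $e^{2r/L}$ in place of $\rho$. Then $\sigma^2\sim L/2$, $\mu=r+o(\sigma)$ and $\rho^{-r}\Phi(\rho)\sim\exp(-r^2/L+O(r^4/L^3))$. So $T_\cl(X,r)\sim2e^{-r^2/L}|S_\cl(X)|/\sqrt{\pi L}$ for each class with the parity of $r$, and the last formula follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moments}]
Put $z=2^k$, so that $|\Sel_2(E^d/\Q)|^k=z^{d_2(E^d)+1}$. Constants may now depend on $k$. The twists with $d_2(E^d)>cL^2$ contribute
$$\ll2^{-cL^2}\sum_{d\in S(X)}(2z)^{2\omega(d)}=o(X)$$
to $\sum_dz^{d_2(E^d)}$, and hence also to $\sum_dz^{t(d)}$. Since $\sum_r\alpha_rz^r$ converges, \eqref{classwise} gives
$$\sum_{d\in S_\cl(X)}z^{d_2(E^d)}=(1+o(1))\sum_{d\in S_\cl(X)}z^{t(d)}+O(X).$$
Now apply Theorem \ref{LLT}(ii), noting that $\Phi(z)\to\infty$.
\end{proof}

We end with the limitation on the range mentioned in the introduction.

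\begin{proposition}\label{barrier}
Suppose that for some $\vartheta>2$ we have $N(X,r)\ll\alpha_rX+T(X,r)$ uniformly for $r\le L^\vartheta$. Then, as $|d|\to\infty$ through squarefree integers,
$$d_2(E^d)\le\Big(\frac\vartheta{\vartheta-1}+o(1)\Big)\frac{\log|d|}{\log\log|d|}.$$
\end{proposition}
\begin{proof}
Let $r=d_2(E^d)$. It suffices to show that $\log|d|\ge(1-1/\vartheta-o(1))\,r\log r$ as $r\to\infty$, so we may assume that $|d|\le r^r$. Define $X$ by $L^\vartheta=r+4$. Then $|d|=X^{o(1)}$.

Sort the primes up to $\sqrt{X/|d|}$ by their square classes at the places in $\Sigma$ and the primes dividing $d$. Taking pairs from the most popular class, we find $\gg X/(|d|4^{\omega(d)}(\log X)^2)$ elements $dpq\in S(X)$ such that $pq$ is a square at all these places. The local conditions for $E^d$ and $E^{dpq}$ differ only at $p$ and $q$, where they have dimension at most 2. So $|d_2(E^{dpq})-r|\le4$.

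On the other hand, $t\le\omega+O(1)$, so the hypothesis and \eqref{omega} give $N(X,j)\le Xr^{-(1-1/\vartheta+o(1))r}$ for $|j-r|\le4$. Since $4^{\omega(d)}=|d|^{o(1)}$ and $\log X=e^{o(r)}$, comparing the two counts proves the claim.
\end{proof}

\appendix

\section{A Sathe--Selberg Theorem for the Tamagawa Ratio}\label{apf}

This appendix proves Theorem \ref{LLT}. We use the Selberg--Delange method \cite[Chapter II.5]{Ten} with an exponent that grows with $X$, as in Hensley's work on $\omega(n)$ \cite{Hensley}, followed by the saddle point method. From here on $s$ is a complex variable, and $\mathcal L(s,\psi)$ is a Dirichlet $L$-function.

\subsection{Mean Values with a Growing Exponent}

Let $M$ be 8 times the product of the odd primes in $\Sigma$, and let $\Xi$ be the group of real Dirichlet characters modulo $M$. It contains the characters $\chi_B$ and $\chi_D$ given by $(B/p)$ and $(D/p)$ at primes $p\nmid M$. At such primes,
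\begin{equation}\label{expand}
z^{g(p)}=\beta(z)+\tfrac14(z-z^{-1})\big(\chi_B(p)-\chi_D(p)\big)+\beta(-z)\,\chi_B\chi_D(p).
\end{equation}

Let $\chi\in\Xi$, let $z$ be complex with $|z|\ge1/4$, and put $R=|z|+4$. Let $f(n)=\chi(n)z^{g(n)}$ for squarefree $n$, and $f(n)=0$ otherwise. By \eqref{expand}, $f(p)=\sum_{\psi\in\Xi}c_\psi\psi(p)$ with $|c_\psi|\le R$. Let $\nu$ be the coefficient of the principal character. Then
$$F(s)=\sum_nf(n)n^{-s}=\prod_\psi\mathcal L(s,\psi)^{c_\psi}\cdot\prod_p\Big((1+f(p)p^{-s})\prod_\psi(1-\psi(p)p^{-s})^{c_\psi}\Big).$$
The product over $p$ is holomorphic and bounded by $\exp(O(R^2))$ for $\re s\ge3/4$.

Put $G(s)=s^{-1}(s-1)^\nu F(s)$. For a small constant $c_1$, this function is holomorphic on the disc $|s-1|\le c_1/\log R$. On that disc, $(s-1)^\nu\prod_\psi\mathcal L(s,\psi)^{c_\psi}$ and the product over $p>4R$ both have logarithm $O(R)$. Mertens' theorem in progressions gives $\sum_{p\le4R}f(p)p^{-s}=\nu\log\log R+O(R)$ there. Hence
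\begin{equation}\label{G}
G(s)=e^{O(R)}(\log R)^{-\nu}\prod_{p\le4R}(1+f(p)p^{-s})
\end{equation}
on the disc. The last product is at most $\prod_{p\le4R}(1+2R/p)=e^{O(R)}$ in absolute value.

\begin{lemma}\label{SDlemma}
Let $1/2\le|z|\le L$ and $\sqrt X\le x\le X$, and put $\Lambda=\log x/(R\log R)$. Then
$$\sum_{n\le x}f(n)=\frac{G(1)}{\Gamma(\nu)}\,x(\log x)^{\nu-1}+O\Big(e^{O(R)}\frac{x\Lambda^{\re\nu}}{(\log x)^2}\Big),$$
and the main term is $O(e^{O(R)}x\Lambda^{\re\nu}/\log x)$.
\end{lemma}
\begin{proof}
Apply Perron's formula on the line $\re s=1+1/\log x$, truncated at height $T=\exp(\sqrt{\log x})$. We have $|f(n)|\le R^{\omega(n)}$. Treating the terms with $|n-x|\le x/\sqrt T$ by Cauchy's inequality and the others trivially, we see that the truncation error is at most $xT^{-1/4}\exp(O(L^3))$.

Move the contour to the line $\re s=1-c_2/\sqrt{\log x}$, keeping a loop that runs along both sides of the real axis and around the circle $|s-1|=R/\log x$. If the constant $c_2$ is small, the contour stays in the classical zero-free region of the finitely many functions $\mathcal L(s,\psi)$. Off the loop we have $\log\mathcal L(s,\psi)\ll L$, so $|F(s)|\le\exp(O(L^2))$. The truncation error and the contour off the loop therefore contribute $O(x\exp(-c_3\sqrt{\log x}))$ for some $c_3>0$. This is acceptable, since $\Lambda^{\re\nu}\ge\exp(-O(L^2))$.

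After the substitution $s=1+w/\log x$, the loop contributes
$$\frac{x(\log x)^{\nu-1}}{2\pi i}\int G\Big(1+\frac w{\log x}\Big)w^{-\nu}e^w\,dw,$$
taken over a Hankel contour of radius $R$ truncated at $|w|=c_2\sqrt{\log x}$. By \eqref{G} and Cauchy's estimate,
$$G(1+w/\log x)=G(1)+O\big(e^{O(R)}(\log R)^{-\re\nu}|w|/\log x\big)$$
on this contour. On the full Hankel contour, $|w^{-\nu}|\le e^{\pi R}R^{-\re\nu}(|w|/R)^R$. Since $\int_0^\infty u(u/R)^Re^{-u}\,du=e^{O(R)}$, it follows that
$$\int|w^{1-\nu}e^w|\,|dw|\le e^{O(R)}R^{-\re\nu}.$$
The part of the contour beyond the truncation is again negligible. Hankel's formula $\frac1{2\pi i}\int w^{-\nu}e^w\,dw=1/\Gamma(\nu)$ now gives the asymptotic formula, and also the bound $|1/\Gamma(\nu)|\le e^{O(R)}R^{-\re\nu}$. With \eqref{G}, this bounds the main term.
\end{proof}

\subsection{Application to the Tamagawa Ratio}

\begin{proof}[Proof of Theorem \ref{LLT}]
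When $\chi$ is principal we have $\nu=\beta(z)$ and $G(1)/\Gamma(\nu)=\delta_M\lambda(z)$, where $\delta_M$ is the density of the squarefree numbers prime to $M$. By \eqref{G} and Stirling's formula,
\begin{equation}\label{lambda}
|\lambda(z)|\le e^{O(R\log R)}\ \text{ for }|z|\ge\tfrac14,\qquad\lambda(z)=e^{O(R)}(R\log R)^{-\beta(z)}\ \text{ for real }z\ge\tfrac14.
\end{equation}
If $\re z>0$, then $\re\beta(z)\ge1/2$ and each factor $1+f(p)/p$ has real part at least 1. So on the region $\re z>0$, $|z|\ge1/4$, the function $\lambda$ has a holomorphic logarithm of size $O(R\log R)$. By Cauchy's estimate, the first two derivatives of $\log\lambda$ with respect to $\log z$ are $O(R\log R)$ when $|z|\ge1/2$ and $|\arg z|\le\pi/4$. This proves \eqref{mu}.

The elements of $S_\cl(X)$ are the numbers $d_0n$, where $n\le x=X/|d_0|$ is squarefree and positive and $\chi(n)$ has a prescribed value $\epsilon_\chi=\pm1$ for each $\chi\in\Xi$. The latter condition is detected by $|\Xi|^{-1}\sum_\chi\epsilon_\chi\chi(n)$.

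Let $|z|=\rho$. By \eqref{lambda},
$$x\rho^{-t_\cl}\Phi(\rho)=e^{O(R)}x\Lambda^{\beta(\rho)}/\log x.$$
Choose $c_0$ so small that the factors $e^{O(R)}$ here and in Lemma \ref{SDlemma} are together $O((\log X)^{1/10})$. That lemma then gives
\begin{equation}\label{twosums}
z^{t_\cl}\sum_{n\le x}f(n)=O\Big(\frac{x\Phi(\rho)}{(\log X)^{1/3}}\Big)+
\begin{cases}\delta_Mx\Phi(z)&\text{if $\chi$ is principal,}\\0&\text{if }\re\nu\le\beta(\rho)-\frac12.\end{cases}
\end{equation}
By \eqref{expand}, the second case covers every nonprincipal $\chi\ne\chi_B\chi_D$. It also covers $\chi_B\chi_D$ when $z=\rho$.

Taking $z=1$ gives $|S_\cl(X)|\sim\delta_Mx/|\Xi|$, and taking $z=\rho$ then gives the first part of (ii). The multiples of $q$ contribute at most $\rho^{t_\cl+g(q)}\sum_{n\le X/q}f(n)$, with $\chi$ principal and $z=\rho$. Since $\beta(\rho)\ge1$, the second part of (ii) follows from Lemma \ref{SDlemma} applied at $X/q$.

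For (i), we pick out the $n$ with $t_\cl+g(n)=u$ by integrating over $|z|=\rho$. Since $u$ has the parity of $\cl$, those of them that are prime to $M$ satisfy $\chi_B\chi_D(n)=(-1)^{g(n)}=\epsilon_{\chi_B\chi_D}$. So $\chi_B\chi_D$ contributes exactly as much as the principal character, and \eqref{twosums} yields
$$\frac{\rho^u\,T_\cl(X,u)}{\Phi(\rho)|S_\cl(X)|}=\frac{1+o(1)}\pi\int_{-\pi}^{\pi}\frac{\Phi(\rho e^{iy})}{\Phi(\rho)}e^{-iuy}\,dy+O\big((\log X)^{-1/3}\big).$$

We have $R\log R=o(\sigma^2)$. For $|y|\le\pi/4$, the bounds on the derivatives of $\log\lambda$ give
$$\log\frac{\Phi(\rho e^{iy})}{\Phi(\rho)}=i\mu y-\sigma^2(1-\cos y)+\tfrac i4L(\rho-\rho^{-1})(\sin y-y)+O(y^2R\log R).$$
Combining this with \eqref{lambda} for $\pi/4<|y|\le\pi$, we see that $|\Phi(\rho e^{iy})|\le\Phi(\rho)e^{-\sigma^2y^2/10}$ on the whole range. Moreover, for each fixed real $v$,
$$e^{-i\mu v/\sigma}\,\Phi(\rho e^{iv/\sigma})/\Phi(\rho)\longrightarrow e^{-v^2/2}$$
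uniformly in $\rho$. Substituting $y=v/\sigma$ and using dominated convergence, we find that the integral equals
$$\frac1\sigma\bigg(\int_{-\infty}^\infty e^{-v^2/2-i(u-\mu)v/\sigma}\,dv+o(1)\bigg)=\frac{\sqrt{2\pi}}\sigma\Big(e^{-(u-\mu)^2/2\sigma^2}+o(1)\Big),$$
uniformly in $u$ and $\rho$. Since $\sigma\ll L$, the error $(\log X)^{-1/3}$ is $o(1/\sigma)$, and (i) follows.
\end{proof}

\end{document}
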